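\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\labelenumi}{(\roman{enumi}).}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\E{\mathcal E}\def\T{\mathcal T}\def\A{\mathcal A}\def\X{\mathcal X}
\def\I{\mathcal I}\def\V{\mathcal V}\def\J{\mathcal J}\def\M{\mathcal M}
\def\PP{\mathcal P}\def\OO{\mathcal O}\def\DD{\mathcal D}\def\LL{\mathcal L}
\def\eps{\varepsilon}\def\la{\lessapprox}
\newcommand{\ov}{\overline}
\newcommand{\bra}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}\ }

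\begin{document}

\title[Growth of Sobolev Norms in the LLL]{Growth of Sobolev Norms in the Lowest Landau Level and Instability of the Minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Sobolev norms above the energy space of solutions to the cubic Lowest Landau Level equation can grow by an arbitrarily large factor in polynomial time. The initial data can be taken arbitrarily close, in the Schwartz topology, to zero or to any global minimizer of the energy, in particular to the Gaussian. This answers the finite-time form of a question left open by V.~Schwinte and L.~Thomann. The growth is produced by three Gaussians sliding along a very light giant vortex, which acts as a lever.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results.}

\subsection{Physical modelling and motivations}
When a trapped Bose--Einstein condensate rotates at nearly the trapping frequency, its wave function is confined to the Bargmann--Fock space
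$$\E=\{u(z)=e^{-|z|^2/2}f(z),\ f \text{ entire}\}\cap L^2(\C).$$
With $\Pi$ the orthogonal projector onto $\E$, it evolves by the Lowest Landau Level equation
\begin{equation}\label{lll}\tag{LLL}
i\partial_tu=\Pi(|u|^2u),\qquad u(0)=u_0\in\E,
\end{equation}
see \cite{ABN,Nier,GGT}. The same equation governs an invariant subspace of the resonant system of the trapped cubic Schr\"odinger equation \cite{GHT}. The flow preserves
$$\mathcal H(u)=\frac14\int_\C|u|^4,\quad M(u)=\int_\C|u|^2,\quad P(u)=\int_\C(|z|^2-1)|u|^2,\quad Q(u)=\int_\C z|u|^2.$$
For $\mu>0$, the ground states of the condensate are the solutions of
\begin{equation}\label{min}\tag{$\star$}
e_\mu=\min_{u\in\E,\ M(u)=1}\mathcal G_\mu(u),\qquad \mathcal G_\mu=8\pi\mathcal H+\mu P .
\end{equation}
The spreading of the cloud is measured by
$$\|u\|_s=\|(1+|z|^2)^{s/2}u\|_{L^2(\C)} .$$
On $\E$ these norms are equivalent to the Sobolev norms of the harmonic oscillator \cite[Lemma C.1]{GGT}. Their growth is thus also a transfer of energy to high frequencies.

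\subsection{Mathematical motivation}
G\'erard, Germain and Thomann \cite{GGT} proved that \eqref{min} has a minimizer for each $\mu>0$. Schwinte \cite{Sch} identified it as the Gaussian for $\mu>\frac12$, and as the centred vortex for $\mu$ slightly below $\frac12$. For the vortex lattice regime $\mu\to0$ we refer to \cite{ABN,DS}. Conservation of $M$ and $\mathcal G_\mu$ makes the set of minimizers stable for the norm $\|u\|_1=(P+2M)^{1/2}$.

For $s>1$, to our knowledge, only upper bounds are available. Improving on \cite{GGT}, Schwinte and Thomann \cite{ST} showed that for integers $k\ge3$
\begin{equation}\label{upper}
\|u(t)\|_k\le C_k\|u_0\|_k\big(1+\|u_0\|_1^2|t|\big)^{(k-1)/4}.
\end{equation}
They also obtained growing solutions, in the form of travelling waves, for two coupled equations with interactions of opposite signs. Conservation of $Q$ forbids such waves for \eqref{lll} and for the coupled system with the physical sign. In both cases they left the following question open:
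\begin{center}
Can the norms $\|u(t)\|_s$, $s>1$, become large?
\end{center}

For the cubic Schr\"odinger equation on $\mathbb T^2$ this is a question of Bourgain. There, arbitrarily large growth was obtained by Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}, time estimates by Guardia and Kaloshin \cite{GK}, and an infinite cascade in a recent preprint of Chen \cite{Chen}. For the harmonic oscillator with an added time-dependent potential, see \cite{FR,Cha,Tho}. The particular difficulty of \eqref{lll} is its locality. No symmetry changes the length scale, and two bumps at distance $d$ interact with a strength of order $e^{-cd^2}$.

\subsection{Main results.}

\subsubsection{Instability of the global minimizers}
Let $\phi_k(z)=(\pi k!)^{-1/2}z^ke^{-|z|^2/2}$, $k\geq0$, be the standard orthonormal basis of $\E$.

\begin{theorem}\label{th1}
Let $\mu>0$, let $u_*$ be a global minimizer of \eqref{min}, and let $s>1$, $N\ge1$. There is $C>0$ such that, for every sufficiently large $K$, there are a solution $u$ of \eqref{lll} and a time $0<T\le K^C$ with
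$$\|u(0)-u_*\|_N\le \frac1K,\qquad \|u(T)\|_s\ge K .$$
Moreover $u(0)-u_*$ is a finite linear combination of the $\phi_k$.
\end{theorem}

\begin{remark}
The condition $s>1$ is optimal, since $\|u\|_1$ is conserved. The index $N$ may be much larger than $s$. The solution depends on $K$: we do not obtain a single trajectory which is unbounded as $t\to\infty$, and that problem remains open.
\end{remark}

The mechanism is as follows. The giant vortex $\phi_n$ is a stationary wave concentrated on a circle of radius $\sqrt n$, which we call the \emph{ring}. A Gaussian placed near the ring drifts along it, clockwise if it is outside and counterclockwise if it is inside. We place three Gaussians, the \emph{pegs}, along a short arc: outside, inside, outside. The ring cannot cross them, so it is held in place however light it is, and we take it so light that $\|\cdot\|_N$ hardly sees it. The first two pegs are heavier and approach each other slightly. The angular momentum they release goes to the third one, which travels very far.

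The ring is linearly unstable, with about $\sqrt n$ unstable modes, and the motion of the pegs is much slower than this instability. We choose the masses so that the four waves have a common period up to a phase, and we construct an almost invariant manifold for the period map. We then control the oscillating normal directions with the symplectic form, and remove the unstable ones by a degree argument.

\begin{remark}
Several general ideas are borrowed. Effective dynamics of weakly coupled oscillating waves, and slow manifolds, are discussed in \cite{AMS,MacKay}. Decoupling to high order is classical in adiabatic theory \cite{Nen}. The use of the sign of the symplectic form is due to Krein, see \cite{YS}. A topological choice of the unstable components of a multi-soliton appears in \cite{CMM}. The lever mechanism seems to be new.
\end{remark}

\subsubsection{Relation to the a priori bounds}

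\begin{theorem}\label{th2}
\begin{enumerate}
\item Theorem \ref{th1} also holds with $u_*=0$.
\item For every integer $k\ge3$ there are $c,C>0$ such that, for large $t$,
$$t^c\le\sup\big\{\|u(t')\|_k:\ \|u_0\|_k\le1,\ 0\le t'\le t\big\}\le Ct^{(k-1)/4}.$$
\end{enumerate}
\end{theorem}

Thus the power of $t$ in \eqref{upper} cannot be replaced by a subpolynomial function. Also, no conserved quantity which is bounded near $0$ in the Schwartz topology can control a norm $\|\cdot\|_s$ with $s>1$. Taking two equal components gives the same growth for the coupled system of \cite{ST} with the physical sign.

\subsection{Plan of the paper}
Section \ref{general} collects general facts on \eqref{lll} and its stationary waves. Section \ref{proof1} proves Theorem \ref{th1}, and Section \ref{proof2} deduces Theorem \ref{th2}.

\section{General Results on (LLL) and Notations}\label{general}

\subsection{Structure of (LLL)}
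We refer to \cite{GGT} for the standard facts of this subsection. We write $\bra{u,v}=\int u\ov v$, $\|\cdot\|=\|\cdot\|_0$ and $\Omega(u,v)=\Im\bra{u,v}$. The orthogonal projector onto the span of the $\phi_k$, $k\in I$, is denoted by $\Pi_I$. For $u=\sum a_k\phi_k$ we have $\|u\|_s^2\asymp\sum(1+k)^s|a_k|^2$.

From now on we rescale time by $2\pi$, so that the equation reads $i\partial_tu=\T(u)$ with
\begin{equation}\label{modes}
\T(u)=2\pi\Pi(|u|^2u)=\sum_{k+l=p+q}\sqrt{\beta_{kl}\beta_{pq}}\;\ov{a_l}a_pa_q\,\phi_k,\qquad \beta_{kl}=2^{-k-l}\binom{k+l}k .
\end{equation}
Since $\|u\|_{L^\infty}\le\|u\|$ on $\E$, $\T$ is a bounded cubic map, and the flow $\Phi_t$ is global and smooth on $\E$. The real-linear operator $D\T(u)w=2\pi\Pi(2|u|^2w+u^2\ov w)$ is symmetric for $\Re\bra{\cdot,\cdot}$, so $D\Phi_t$ preserves $\Omega$.

Let $\mathsf a\phi_k=\sqrt k\phi_{k-1}$ and $\Gamma_\zeta=\ov\zeta\mathsf a^*-\zeta\mathsf a$. The magnetic translation $R_{-\zeta}=e^{\Gamma_\zeta}$ is unitary, commutes with $\T$, and satisfies
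\begin{gather}
|R_{-\zeta}u(z)|=|u(z-\zeta)|,\qquad R_{-\zeta-\xi}=e^{-i\Im(\ov\zeta\xi)}R_{-\zeta}R_{-\xi},\qquad \Omega(\Gamma_\xi\phi_k,\Gamma_\zeta\phi_k)=\Im(\ov\xi\zeta),\label{weyl}\\
|\bra{u,R_{-\zeta}\phi_0}|=\sqrt\pi|u(\zeta)|,\qquad R_{-\zeta}\phi_1=(\mathsf a^*-\zeta)R_{-\zeta}\phi_0 .\label{repro}
\end{gather}
The function $k\log r-r^2/2$ is maximal at $\sqrt k$ and has second derivative $-1-k/r^2$. Hence
\begin{equation}\label{pt1}
|\phi_k(z)|\le e^{-(|z|-\sqrt k)^2/2},
\end{equation}
and, if $x=|z|-\sqrt n$ satisfies $|x|\le\sqrt n/2$,
\begin{equation}\label{pt2}
|\phi_n(z)|^2=\kappa\, e^{-2x^2+O(|x|^3/\sqrt n)},\qquad \kappa=\frac{n^ne^{-n}}{\pi n!}\asymp n^{-1/2}.
\end{equation}

\subsection{Some facts on stationary waves}
For $\omega=m\beta_{nn}$, the function $\sqrt m\,e^{-i\omega t}\phi_n$ is a solution. By \eqref{modes}, a perturbation $e^{-i\omega t}\sum x_k\phi_k$ obeys the linearized equation
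\begin{equation}\label{lin}
i\dot x_{n+k}=\omega\big((2t_k-1)x_{n+k}+b_k\ov{x_{n-k}}\big),\qquad t_k=\frac{\beta_{n,n+k}}{\beta_{nn}},\quad b_k^2=\frac{\beta_{n+k,n-k}}{\beta_{nn}},
\end{equation}
for $k\ge-n$, with $b_k\geq0$, and $b_k=0$ if $k>n$. For $n=0$ we have $t_k=2^{-k}$. This block structure is known \cite{GHT,GGT}. We need a quantitative description of it for large $n$. Put
$$s_k=t_k+t_{-k}-1,\qquad \Delta_k=s_k^2-b_k^2\qquad(1\le k\le n),$$
and define $x_*>0$ by $e^{-x_*^2/4}=\sqrt2-1$.

\begin{lemma}\label{ring}
Assume that $n$ is large and that
\begin{equation}\label{goodn}
\operatorname{dist}(x_*\sqrt n,\Z)\ge1/4 .
\end{equation}
Then $|\Delta_k|\ge cn^{-2}$ for $1\le k\le n$, with an absolute constant $c>0$. For $k=1$, we have $s_1>0$ and $\sqrt{\Delta_1}=t_{-1}-t_1=\frac1{2(n+1)}$. If $k\ge2$ and $\Delta_k>0$, then $s_k<0$ and
\begin{equation}\label{sigma}
cn^{-1/4}\le\sqrt{\Delta_k}\pm(t_k-t_{-k})\le1 .
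\end{equation}
\end{lemma}

\begin{proof}
We have $t_0=b_0=1$, $t_k/t_{k-1}=\frac{2n+k}{2(n+k)}$ and $b_k^2/b_{k-1}^2=\frac{n-k+1}{n+k}$. This gives the case $k=1$ and shows that $t_{\pm k}$ and $b_k$ are nonincreasing in $k\ge0$. Summing logarithms, we get for $|k|\le n/2$
\begin{equation}\label{logs}
\log t_k=-\frac{k(k+1)}{4n}+\frac{k(k+1)(2k+1)}{16n^2}+O\Big(\frac{k^4}{n^3}\Big),\quad
\log b_k=-\frac{k^2}{2n}+\frac{k^2}{4n^2}+O\Big(\frac{k^4}{n^3}\Big).
\end{equation}
Let $k\ge2$ and $q=k^2/4n\le3$. Then $t_k-t_{-k}=O(n^{-1/2})$ and
$$t_k+t_{-k}=2e^{-q}+\frac{7q}{4n}+O\Big(\frac{q^2}n\Big),\qquad b_k=e^{-2q}+\frac qn+O\Big(\frac{q^2}n\Big).$$
Therefore
$$b_k-s_k=(1-e^{-q})^2-\frac{3q^2}{k^2}+O\Big(\frac{q^2}n\Big),\qquad b_k+s_k=e^{-2q}+2e^{-q}-1+O\Big(\frac1n\Big).$$
If $q\le0.1$, the first quantity is at least $q^2/10$ and the second is at least $1$. If $0.1\le q\le3$, the first is at least $c$. The main term of the second vanishes only at $k/\sqrt n=x_*$, and this zero is simple, so $|b_k+s_k|\ge cn^{-1/2}$ by \eqref{goodn}. This proves the lower bounds and the sign of $s_k$ for $q\le3$.

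For $q>3$, monotonicity gives $t_{\pm k}\le0.14$ and $b_k\le0.02$, which suffices. The upper bound in \eqref{sigma} follows from $\sqrt{\Delta_k}\le1-t_k-t_{-k}$.
\end{proof}

The only property of the minimizers that we use is the following one. By homogeneity, the functional $F_\mu=8\pi\mathcal H+\mu MP-e_\mu M^2$ is non-negative, and it vanishes at every minimizer.

\begin{lemma}\label{tail}
If $\frac12\le M(u)\le2$, then $\|\Pi_{[J,\infty)}u\|^2\le C_{q,\mu}(F_\mu(u)+J^{-q})$ for all $J,q\ge1$.
\end{lemma}

\begin{proof}
Let $u''=\Pi_{[J,\infty)}u$, $u'=u-u''$ and $y(J)=\|u''\|^2$. Since $F_\mu(u')\ge0$ and $\mathcal H$ is convex,
$$F_\mu(u)\ge F_\mu(u)-F_\mu(u')\ge4\Re\bra{\T(u'),u''}+\tfrac12\mu Jy(J)-Cy(J).$$
By \eqref{modes}, $\Pi_{[J,\infty)}\T(\Pi_{[0,J/2)}u)=0$, so the scalar product is $O(y(J/2))$. Thus $y(J)\le CJ^{-1}(F_\mu(u)+y(J/2))$, and we iterate.
\end{proof}

\section{Proof of Theorem \ref{th1}}\label{proof1}

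\subsection{Preliminaries: parameters and a barrier}
Let $\ell=K^\gamma$ with $\gamma=\max(2,\frac{N+4}{s-1})$. This is the distance that the third peg will travel. Choose $n\in[\ell^6,2\ell^6]$ satisfying \eqref{goodn}, which is possible because the increments of $x_*\sqrt n$ tend to $0$. Set
$$L=\sqrt n,\qquad \eps=L^{-A}=e^{-2D^2/3},\qquad \delta=\eps^{0.01}.$$
Here $A$ is a large constant, independent of $K$, and $D>0$ is defined by the middle identity.

The ring has index $0$ and the pegs have indices $1,2,3$. We put $n_0=n$ and $n_1=n_2=n_3=0$. For some $\alpha\in[2,2.1]$, to be fixed in Proposition \ref{split}, let
$$m_0=L^{-2N-2},\quad \omega_0=m_0\beta_{nn},\quad \tau=\frac\alpha{\omega_0},\qquad m_j=\omega_j=\frac{\alpha+2\pi2^{q_j}}\tau\quad(j=1,2,3).$$
The integers $q_1=q_2$ and $q_3$ are chosen, independently of $\alpha$, so that
\begin{equation}\label{masses}
m_1=m_2\asymp K^{-2N-4},\qquad m_3\asymp m_1\ell^{-2}.
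\end{equation}
They tend to infinity with $K$, since $\tau\asymp L^{2N+3}$. Note that $m_0L^2=o(m_1)$. As $e^{i\omega_j\tau}=e^{i\alpha}$, each $\sqrt{m_j}\phi_{n_j}$ is a fixed point of the \emph{period map}
$$\Psi=e^{i\alpha}\Phi_\tau .$$

\emph{Conventions.} We write $X\la Y$, or $X=O^*(Y)$, if $|X|\le L^CY$ for $K$ large, where $C$ does not depend on $A$. The threshold on $K$ may depend on $A$. For instance $\tau$, $m_j^{\pm1}$ and $e^{O(D)}$ are all $\la1$. If $X\la\eps^a$ and $a'<a$, then $|X|\le\eps^{a'}$ once $A$ is large. We use this finitely many times, and this determines $A$. A quantity is \emph{negligible} if it is $O(L^{-q})$ for every $q$. The symbol $o(1)$ refers to $K\to\infty$ with $A$ fixed.

The first lemma says that a nearly empty range of modes stays empty and separates the dynamics on its two sides. For $I=[J_1,J_2]$ we write $\lambda I=[J_1/\lambda,\lambda J_2]$ and $I^+=(\log L)I$.

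\begin{lemma}\label{barrier}
Let $u$ be a solution with $\|u\|\le2$, let $T\le\eps^{-1.01}$, and let the endpoints $J_1<J_2$ of $I$ belong to $\{0\}\cup[K/2,\infty]$. Assume that $\Pi_{I^+}u(0)$ is negligible and that $\|\Pi_{I^+}u\|\le\eps^{0.55}$ on $[0,T]$. Then $\Pi_Iu$ is negligible on $[0,T]$.

If $I=[K/2,2K]$, then both $u_{\rm lo}=\Pi_{[0,K)}u$ and $u_{\rm hi}=u-u_{\rm lo}$ solve the equation on $[0,T]$ up to a negligible source.
\end{lemma}

\begin{proof}
Consider a term of \eqref{modes} with $k+l=p+q=S$ in which one index is more than twice another. One of the four indices then lies outside $[S/3,2S/3]$, so the coefficient is at most $e^{-cS}$ by the binomial tail bound. The sum of all such terms with $S\ge K/(2\log L)$ is negligible. Hence $y_i=\sup_{[0,T]}\|\Pi_{2^iI}u\|$ satisfies, when $2^{i+1}\le\log L$,
$$y_i\le CTy_{i+1}^3+\text{negligible}\le\eps^{0.05}y_{i+1}+\text{negligible}.$$
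The number of available iterations tends to infinity, so $y_0$ is negligible.

The sources in the equations for $u_{\rm lo}$ and $u_{\rm hi}$ consist of terms with indices on both sides of $K$. Such a term either is of the kind just discarded or has all its indices in $[K/2,2K]$.
\end{proof}

\subsection{The four waves and their interactions}
Let $p=(z_j,\theta_j,\rho_j)_{0\le j\le3}\in(\C\times\R\times\R)^4$ and $r_j=|z_j-z_0|$. We set
$$G_j=e^{i\theta_j}R_{-z_j},\qquad U_j(p,t)=\sqrt{m_j(1+\delta\rho_j)}\;e^{-i\omega_j(1+\delta\rho_j)t}\,G_j\phi_{n_j}.$$
Each $U_j$ is an exact solution. We put $U(p,t)=\sum_jU_j(p,t)$ and $U(p)=U(p,0)$.

Let $\PP$ be the set of $p$ such that $|\rho_j|\le1$ and $|z_j|\le2L$ for all $j$, and such that, for distinct pegs $i,j$,
\begin{equation}\label{domain}
|r_j-L|\ge D-1,\qquad |z_i-z_j|\ge K/2,\qquad |z_j|\ge K/2,\qquad |z_0|\ge L+K/2 .
\end{equation}
The estimates of Sections 3.2--3.4 and 3.6 are uniform on a neighbourhood of $\PP$ of fixed radius at most $1$. We shrink this radius finitely many times without comment.

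For a smooth function $g$ of $p$, we write $g=\OO(\eps^a)$ if $g$ and each of its derivatives are $\la\eps^a$. The interpolation inequality $\|g\|_{C^j}\le C\|g\|_{C^0}^{1-j/k}\|g\|_{C^k}^{j/k}$ on balls gives
\begin{equation}\label{interp}
g=\OO(1)\ \text{ and }\ g\la\eps^a\quad\Longrightarrow\quad g=\OO(\eps^{a'})\ \text{ for all }a'<a .
\end{equation}

We call $G_j\phi_k$, $|k-n_j|\le1$, the \emph{profiles} of the wave $j$. The interaction energy is
$$h=m_0\sum_{j=1}^3m_jV(r_j),\qquad V(r)=2\pi\int_\C|\phi_n(z)|^2|\phi_0(z-r)|^2 .$$

\begin{lemma}\label{inter}
\begin{enumerate}
\item If $g,g'$ are profiles of different waves, then
$$\|gg'\|_{L^2\cap L^\infty}\la\eps^{1/2},\qquad \|g^2g'\|_{L^2}\la\eps^{3/5},\qquad \bra{g,g'}\la\eps^{3/2}.$$
These quantities are negligible if both waves are pegs. In particular $F=\T(U)-\sum_j\T(U_j)$ satisfies $\|F\|\la\eps^{3/5}$.
\item Let $V_*(x)=\frac{2\pi}{\sqrt3}\kappa e^{-2x^2/3}$. Uniformly in $x\ge-L$, and up to negligible terms,
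$$V(L+x)=(1+o(1))V_*(x),\qquad V'(L+x)=\big(-\tfrac43x+o(1)\big)V_*(x).$$
In particular $h,\nabla h\la\eps$ and $h=\OO(\eps^{1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). For two pegs, use \eqref{pt1}. For the ring and the peg $j$, let $x=\big||z-z_0|-L\big|$ and $y=|z-z_j|$, so that $x+y\ge D-3$. The region $\max(x,y)\ge L^{1/3}$ is negligible by \eqref{pt1}. Elsewhere the profiles are bounded by $Ce^{-x^2}$ and $C(1+y)e^{-y^2/2}$, by \eqref{pt2}. On $x+y=D$, the minima of $x^2+\frac12y^2$, $2x^2+\frac12y^2$ and $x^2+y^2$ are $\frac13D^2$, $\frac25D^2$ and $\frac12D^2$. This gives the first two bounds. By \eqref{repro} and \eqref{pt2}, the scalar product is $\la e^{-D^2}=\eps^{3/2}$.

(ii). We have
$$V(r)=2\int|\phi_n(r+\zeta)|^2e^{-|\zeta|^2},\qquad V'(r)=4\int|\phi_n(r+\zeta)|^2\,\Re\zeta\;e^{-|\zeta|^2}.$$
Up to negligible terms we may assume $|x|,|\zeta|\le L^{1/10}$. There, $|\phi_n(L+x+\zeta)|^2=\kappa e^{-2(x+\Re\zeta)^2}(1+O(L^{-1/2}))$, and the Gaussian integrals give the formulas. The last assertion follows from \eqref{interp}.
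\end{proof}

We now isolate the modes attached to each wave. Let
$$E_0=\operatorname{span}\{\phi_k:|k-n|\le LD/2\},\qquad E_j=\operatorname{span}\{\phi_k:k\le D^2/16\}\quad(j=1,2,3).$$
Let $E$ be the external orthogonal sum of these four spaces, and define
$$\I(p):E\to\E,\qquad \I(p)(x_j)_j=\sum_jG_jx_j .$$
Then $\dim E=O(LD)$ and $\I=\OO(1)$. By \eqref{pt1}, basis vectors of $G_iE_i$ and $G_jE_j$, $i\neq j$, concentrate on circles at distance at least $D/2-4$. Their scalar product is therefore $\la e^{-D^2/16}=\eps^{3/32}$. Hence $\I^*\I=1+\OO(\delta)$, and
$$\V=\I(\I^*\I)^{-1/2}=\I+\OO(\delta)$$
is a complex-linear isometry with the same range as $\I$.

We say that $u$ is \emph{localized} if $\Pi_Iu$ is negligible for $I=[0,K^{2-a}]$ and $I=[L^{2+a},\infty)$, for each $a\in(0,1)$. By \eqref{pt1} and \eqref{domain}, unit vectors in the range of $\I$ are localized.

Let $\X^c\subset E$ be the real space of dimension $16$ whose $j$-th component is $\{(\lambda+\Gamma_\zeta)\phi_{n_j}:\lambda,\zeta\in\C\}$. By \eqref{weyl}, $\Omega$ is nondegenerate on $\X^c$, with inverse $\la1$. Also $DU(p)=\I(p)\Xi(p)$, where $\Xi(p):\R^{16}\to\X^c$ is given by
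\begin{equation}\label{Xi}
(\Xi(p)g)_j=\sqrt{m_j(1+\delta\rho_j)}\Big(\Gamma_{g_{z_j}}+ig_{\theta_j}-i\Im(\ov{z_j}g_{z_j})+\frac{\delta g_{\rho_j}}{2(1+\delta\rho_j)}\Big)\phi_{n_j}.
\end{equation}
Thus $\Xi(p)=\Xi_1(p)\Lambda$, where $\Xi_1^{\pm1}=\OO(1)$ and the constant matrix $\Lambda$ multiplies the $\rho$-components by $\delta$.

\subsection{Study of the linearized period map}
Let $\A_E$ be the real-linear operator on $E$ which acts on $E_j$ as the time-$\tau$ flow of \eqref{lin}, with $(n,\omega)$ replaced by $(n_j,\omega_j)$. Set
$$\M(p)=\V\A_E\V^*+e^{i\alpha}(1-\V\V^*).$$

\begin{lemma}\label{period}
Let $\|v-U(p)\|\le\eps^{1/2}$. For $0\le t\le\tau$, each derivative of $\Phi_t$ at $v$ is $\la1$, and
$$\|\Phi_tv-U(p,t)\|\la\|v-U(p)\|+\eps^{3/5},\qquad \|D\Psi(v)-\M(p)\|\la\delta .$$
A negligible source in the equation changes the solution on $[0,\tau]$ by a negligible amount.
\end{lemma}

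\begin{proof}
The operator $\LL_j(t)=D\T(\sqrt{m_j}e^{-i\omega_jt}\phi_{n_j})$ preserves $E_j$ and $E_j^\perp$. On $E_j^\perp$ its norm is at most $\delta$. For the pegs this follows from $t_k=2^{-k}$, and for the ring from \eqref{logs} and monotonicity. Let $\LL_E$ be the direct sum of the restrictions to the $E_j$. Lemma \ref{inter} gives
$$D\T(U(p,t))=\sum_jG_j\LL_j(t)G_j^{-1}+O^*(\delta)=\V\LL_E(t)\V^*+O^*(\delta).$$
The propagator of $i\dot w=\V\LL_E\V^*w$ between two times of $[0,\tau]$ is $\la1$. Indeed $\tau\|\LL_0\|\le3\alpha$ for the ring, while for a peg \eqref{lin} consists of rotations and one nilpotent block. The propagator from $0$ to $\tau$ is $e^{-i\alpha}\M(p)$. By Duhamel's formula, a perturbation $O^*(\delta)$ of the generator changes the propagator by $O^*(\delta)$.

Now $w=\Phi_tv-U(p,t)$ satisfies
\begin{equation}\label{weq}
i\dot w=D\T(U)w+F+O(\|w\|^2),
\end{equation}
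and a continuity argument gives the bound on $w$. The linearization along $\Phi_tv$ is then also an $O^*(\delta)$ perturbation of the model. This gives the estimate on $D\Psi$ and the last assertion. Higher derivatives of $\Phi_t$ solve the same linear equation, with sources polynomial in the lower ones.
\end{proof}

It is convenient to compare $\M(p)$ with an operator that does not depend on $p$. On $\X=\E\oplus E$, define
$$\A=e^{i\alpha}\oplus\A_E,\qquad \J(p)(u,x)=\big((1-\V\V^*)u+\V x,\ \V^*u\big).$$
Then $\J=\OO(1)$ is a unitary involution, and
\begin{equation}\label{conj}
\J(p)\,(\M(p)\oplus e^{i\alpha})\,\J(p)=\A .
\end{equation}
We regard $\X$ as a real space. The imaginary unit of its complexification is denoted by $\mathbf i$, and $\Omega$ is extended bilinearly.

\begin{prop}\label{split}
For a suitable $\alpha\in[2,2.1]$, there is an $\A$-invariant splitting
$$\X=\X^c\oplus\X^e\oplus\X^u\oplus\X^s,\qquad \X^e_\C=\X^+\oplus\X^-,\qquad \X^-=\ov{\X^+},$$
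with $\E\subset\X^e$ and $\X^u,\X^s\subset E$. The five blocks $c,+,-,u,s$ are orthogonal for a Hilbert norm satisfying $|x|\la\|x\|\la|x|$, and:
\begin{enumerate}
\item $\X^c$ is $\Omega$-orthogonal to the other blocks, on which $(1-\A)^{-1}\la1$.
\item $|\A x|\ge(1+L^{-3})|x|$ on $\X^u$, and $|\A x|\le(1-L^{-3})|x|$ on $\X^s$.
\item $\mathbf i\,\Omega(x,\ov x)=|x|^2$ on $\X^+$.
\item If $B$ is off-diagonal for the five blocks, the equation $\A Z-Z\A=-B$ has a unique off-diagonal solution. It satisfies $|Z|\la|B|$, and it is real if $B$ is real.
\end{enumerate}
\end{prop}

\begin{proof}
\step{Step 1: Reduction of each block.}
The blocks $k=0$ of \eqref{lin}, and the mode $k=1$ of each peg, lie in $\X^c$. On them $(\A-1)^2=0$. For the ring and $k\ge1$, the vector $X=(x_{n+k},\ov{x_{n-k}})$ satisfies
$$i\dot X=\omega_0\left[t_k-t_{-k}+\begin{pmatrix}s_k&b_k\\-b_k&-s_k\end{pmatrix}\right]X .$$
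On this block $\Omega$ is the imaginary part of $[X,X']=X_1\ov{X_1'}-X_2\ov{X_2'}$. The eigenvalues of the matrix in brackets are $t_k-t_{-k}\pm\sqrt{\Delta_k}$. By Lemma \ref{ring}, the eigenprojections are $\la1$.

If $\Delta_k<0$, then $\A$ acts on the two eigenlines by scalars of modulus $e^{\pm\alpha|\Delta_k|^{1/2}}$. We put these lines in $\X^u$ and $\X^s$, which gives (ii).

If $\Delta_k>0$, there are eigenvectors $X_\pm$ with eigenvalues $t_k-t_{-k}\pm\operatorname{sgn}(s_k)\sqrt{\Delta_k}$, such that $[X_\pm,X_\pm]=\pm1$ and $[X_+,X_-]=0$. Their squared Euclidean length is $|s_k|/\sqrt{\Delta_k}\la1$. Writing $X=y_1X_++\ov{y_2}X_-$, we have $\Omega=\Im(y_1\ov{y_1'}+y_2\ov{y_2'})$, and $\A$ rotates $y_1$ and $y_2$. For $k=1$ the line $\C X_+$ is fixed, and it is the space of translations $\Gamma_\zeta\phi_n$, which lies in $\X^c$.

We put all remaining coordinates in $\X^e$, including the modes $k\ge2$ of the pegs and the whole of $\E$. Thus $\X^e$ has complex coordinates $y_\nu$ in which
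$$\Omega=\Im\sum y_\nu\ov{y_\nu'},\qquad \A:y_\nu\mapsto e^{i\vartheta_\nu}y_\nu .$$
We take $|x|^2=\sum|y_\nu|^2$ on $\X^e$. Let $e_\nu,e_\nu'$ be the real vectors $y_\nu=1$ and $y_\nu=i$, and let $\X^+$ be spanned by the $e_\nu-\mathbf ie_\nu'$. Then (iii) holds, and the eigenvalues of $\A$ on $\X^\pm$ are $e^{\pm\mathbf i\vartheta_\nu}$. The $\Omega$-orthogonality in (i) is clear from these formulas.

\step{Step 2: Choice of $\alpha$.}
Modulo $2\pi$, the angles $\vartheta_\nu$ are:
\begin{itemize}
\item $\alpha$ on $\E$;
\item for the ring, $-\alpha/(n+1)$, and $\alpha$ times the numbers in \eqref{sigma};
\item for the peg $j$, the numbers $\alpha(1-2^{-l})-2\pi2^{q_j-l}$ with $l\ge1$.
\end{itemize}
All of them have a representative in $[cn^{-1/4},\alpha]$, and we call them regular, except $-\alpha/(n+1)$ and the angles
$$\vartheta_j^*=\alpha(1-2^{-q_j-1})-\pi\in[-1.2,-1].$$
Hence the sum of two angles is at distance at least $L^{-3}$ from $2\pi\Z$, except possibly when it is the sum of some $\vartheta_j^*$ and a regular angle. There are $O(LD)$ such sums. Each takes values in $(-2,2)$ and is an affine function of $\alpha$ with slope at least $\frac12$. Removing a set of $\alpha$ of measure $O(DL^{-2})$, we obtain the same bound for them.

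\step{Step 3: Conclusion.}
The spectra of $\A$ on the five blocks are now at mutual distance at least $cL^{-3}$. There are $O(LD)$ distinct eigenvalues, the spectral projections are $\la1$, and the only nilpotent part has square zero and norm $\la1$. Between two generalized eigenspaces with eigenvalues $\lambda\neq\lambda'$, the map $Z\mapsto\A Z-Z\A$ is $\lambda-\lambda'$ plus a nilpotent operator of order at most two. This proves (i) and (iv). Reality follows from uniqueness.
\end{proof}

We write $x^c,x^e,x^+,x^u,x^s$ for the components of $x\in\X$.

\subsection{An almost invariant manifold}
Let $f_0(p)=\OO(\delta)$ be the vector with components $-\delta\rho_j\omega_j\tau$ in the directions $\theta_j$, and zero in the others. Then $e^{i\alpha}U(p,\tau)=U(p+f_0(p))$.

\begin{prop}\label{manifold}
There are maps $W=\OO(\eps^{0.59})$ and $f=f_0+\OO(\eps^{0.58})$ such that, with $U^\sharp=U+W$ and $p'=p+f(p)$,
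\begin{equation}\label{invar}
\Psi(U^\sharp(p))=U^\sharp(p')+\OO(\eps^4).
\end{equation}
Moreover $W(p)$ is localized and is $\Omega$-orthogonal to $\I(p)\X^c$.
\end{prop}

\begin{proof}
Suppose that all the assertions hold, except that the error $e=\Psi(U^\sharp(p))-U^\sharp(p')$ is only $\OO(\eps^a)$ for some $a\ge0.59$. By Lemma \ref{period} and \eqref{interp}, this is true for $W=0$, $f=f_0$ and $a=0.59$. By Lemmas \ref{period} and \ref{barrier}, applied on $[0,\tau]$, the error $e$ is localized. Let $x=\V^*e$, and set
$$f_1=\Xi^{-1}x^c,\qquad W_1=\V(1-\A_E)^{-1}(x-x^c)+(1-e^{i\alpha})^{-1}(1-\V\V^*)e .$$
Then $f_1=\OO(\eps^a/\delta)$, the function $W_1=\OO(\eps^a)$ is localized, and
$$e+(\M-1)W_1=\V x^c .$$
The vector $W_1$ is $\Omega$-orthogonal to $\V\X^c$. Since $\V-\I=\OO(\delta)$, we can make it $\Omega$-orthogonal to $\I\X^c$ by adding an element of $\I\X^c$ of size $\OO(\delta\eps^a)$, and we do so.

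Replace $(W,f)$ by $(W+W_1,f+f_1)$. By Taylor's formula, the new error is
$$e+D\Psi(U^\sharp(p))W_1(p)-W_1(p')-DU(p')f_1+\OO\big(\delta^{-2}\eps^{2a}+\delta^{-1}\eps^{0.59+a}\big).$$
Here $D\Psi(U^\sharp)=\M+\OO(\delta^{1/2})$ by Lemma \ref{period} and \eqref{interp}. Since $f=\OO(\delta)$, we have $W_1(p')=W_1(p)+\OO(\delta\eps^a)$ and
$$DU(p')f_1=\I(p')\Xi_1(p')\Xi_1(p)^{-1}x^c=\V x^c+\OO(\delta\eps^a).$$
The new error is thus $\OO(\delta^{1/2}\eps^a)$. An absolute number of iterations gives \eqref{invar}.
\end{proof}

We next compute the motion on this manifold. Gradients in $z_j$ are viewed as complex numbers.

\begin{prop}\label{law}
For $0\le j\le3$,
$$f_{z_j}=\frac{i\tau}{m_j}\nabla_{z_j}h+O^*(\eps^{1.01}),\qquad f_{\rho_j}=O^*(\eps^{1.01}).$$
\end{prop}

\begin{proof}
Let $w=\Phi_tU^\sharp(p)-U(p,t)$, so that $\|w\|\la\eps^{0.59}$ on $[0,\tau]$. Fix $j$, and let $Z_0$ be $i\phi_{n_j}$ or $\Gamma_\zeta\phi_{n_j}$ with $|\zeta|=1$. By the symmetries of the equation,
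$$Z(t)=e^{-i\omega_j(1+\delta\rho_j)t}G_jZ_0$$
solves $i\dot Z=D\T(U_j)Z$. Lemma \ref{inter} gives $\|(D\T(U)-D\T(U_j))Z\|\la\eps^{1/2}$. From \eqref{weq} and the symmetry of $D\T$,
$$\frac d{dt}\Omega(w,Z)=-\Re\bra{F,Z}+O^*(\eps^{1.09}).$$
At $t=0$ we have $\Omega(w,Z)=0$. Let $\tilde p=p+f_0$ and $g=f-f_0=O^*(\eps^{0.58})$. By \eqref{invar},
$$e^{i\alpha}w(\tau)=DU(\tilde p)g+W(\tilde p)+O^*(\eps^{1.16}),\qquad e^{i\alpha}Z(\tau)=G_j(\tilde p)Z_0 .$$
The term $W(\tilde p)$ is $\Omega$-orthogonal to $G_j(\tilde p)Z_0$, and the scalar products between different waves are $\la\eps^{3/2}$. Therefore
\begin{equation}\label{balance}
\Omega\big((\Xi(\tilde p)g)_j,Z_0\big)=-\int_0^\tau\Re\bra{F,Z}\,dt+O^*(\eps^{1.09}).
\end{equation}

The quantity $\bra{F,Z}$ is a sum of integrals of four profiles, not all from the same wave. Those involving two distinct pegs are negligible. If three factors come from the same wave, then by \eqref{modes} the projection of their product is a multiple of a profile, and the integral is $\la\eps^{3/2}$. Up to these errors we are left with
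\begin{equation}\label{two}
4\pi\int|U_k|^2U_j\ov Z+2\pi\int U_k^2\,\ov{U_j}\,\ov Z,
\end{equation}
summed over those $k$ for which exactly one of $j,k$ equals $0$. Both terms are $\la\eps$.

The first term of \eqref{two} does not depend on time. For $Z_0=i\phi_{n_j}$ its real part vanishes. For $Z_0=\Gamma_\zeta\phi_{n_j}$, by \eqref{weyl}, its real part is
$$\sqrt{m_j}\,m_k\Re\big(\ov\zeta\,\nabla_{z_j}V(|z_j-z_k|)\big)+O^*(\delta\eps).$$
The second term oscillates with frequency $2(\omega_k-\omega_j)+O^*(\delta)$. Since $(\omega_k-\omega_j)\tau\in2\pi\Z\setminus\{0\}$, its integral is $\la\delta$ times its amplitude.

In fact this amplitude is $\la\eps^3$. Indeed, up to conjugation, the second term pairs the product of two peg factors with the product $vv'$ of two ring factors. Move the peg to the origin. Its two factors have indices adding up to at most $1$. By \eqref{modes}, only the coefficients of $v$ and $v'$ on $\phi_0,\phi_1$ contribute, and each of them is $\la\eps^{3/2}$.

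Now insert \eqref{Xi} and \eqref{weyl} in \eqref{balance}. The choice $Z_0=i\phi_{n_j}$ gives $\delta g_{\rho_j}\la\eps^{1.09}$. The other choice gives
$$\Im(\ov{g_{z_j}}\zeta)=-\frac\tau{m_j}\Re(\ov\zeta\,\nabla_{z_j}h)+O^*(\delta\eps).$$
Since $\Im(\ov g\zeta)=\Re(\ov\zeta\, ig)$, the proposition follows.
\end{proof}

\subsection{The lever}
Define $D_0\ge D$ by $m_1e^{-2D_0^2/3}=m_3\eps$, so that $D_0=O(\sqrt{\log K})$. Let $p_{\rm in}$ be given by $\theta_j=\rho_j=0$ and
$$z_0=-i(K+L),\qquad z_1=-iK+iD_0,\qquad z_2=K-iK-iD_0,\qquad z_3=2K-iK+iD_0 .$$
At this point $|r_j-L|=D_0+O(K^2/L)$, with pegs $1,3$ outside the ring and peg $2$ inside, and $h\asymp m_0m_3\kappa\eps$. We say that $p$ has \emph{arrived} if $\Re(z_3-z_2)\ge\ell$. Let $k_*=\lceil\eps^{-1.001}\rceil$.

\begin{prop}\label{lever}
Let $k\le k_*$ and let $p_0,\dots,p_k$ satisfy $|p_0-p_{\rm in}|\le\eps$. Assume that, for each $l<k$, the point $p_l$ lies in $\PP$, has not arrived, and $|p_{l+1}-p_l'|\le\eps^3$. Then $k<k_*$ and $p_k\in\PP$. Moreover $\Re z_2>0$ at $p_k$.
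\end{prop}

\begin{proof}
\step{Step 1: The ring does not cross the pegs.}
By Proposition \ref{law}, the positions move by $O^*(\eps)$ at each step. Up to an error $O^*(\eps^{1.01})$, they follow the Euler scheme of step $\tau$ for $m_j\dot z_j=i\nabla_{z_j}h$. Since $h$ is invariant under rigid motions, this system preserves
\begin{equation}\label{first}
h,\qquad\sum_jm_jz_j,\qquad\sum_{i<j}m_im_j|z_i-z_j|^2 .
\end{equation}
By Lemma \ref{inter}, $h$ varies by $O^*(\eps^{2.01})$ at each step, so $h=(1+o(1))h(p_{\rm in})$ throughout. The two other quantities, and the $\rho_j$, vary by at most $\eps^{0.005}$ in total.

It follows that $V(r_j)\le C\kappa\eps$. On the other hand, $V(r)\ge c\kappa\eps e^{D}$ if $D-2\le|r-L|\le D-1$. Since the steps are small, we have throughout
\begin{equation}\label{sides}
r_1,r_3\ge L+D-1,\qquad r_2\le L-D+1 .
\end{equation}

\step{Step 2: Monotone motion.}
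Let $\zeta=z_2-z_1$ and $\zeta'=z_3-z_2$, and let $e=-i(z_2-z_0)/r_2$ be the direction of the ring near the pegs. We prove by induction that
\begin{equation}\label{boot}
|e-1|\le\tfrac12,\qquad|\zeta-K|\le\tfrac K2,\qquad|z_j|\le4\ell\quad(j=1,2,3).
\end{equation}
This holds at step $0$. If it holds before step $k$, it holds at step $k$ up to $o(1)$, and we shall improve it.

Let $\sigma_j=\tau m_0|V'(r_j)|$. The lower bound on $h$ and Lemma \ref{inter} give $\sigma_1+\sigma_2+\sigma_3\ge L^{-C}\eps$. We have $(z_j-z_0)/r_j=ie+O(\ell/L)$, and \eqref{sides} determines the sign of $V'(r_j)$ up to a negligible term. So the increments of $\zeta$ and $\zeta'$ are respectively
\begin{equation}\label{incr}
-(\sigma_1+\sigma_2)\big(e+O(\ell/L)\big)+O^*(\eps^{1.01}),\qquad(\sigma_2+\sigma_3)\big(e+O(\ell/L)\big)+O^*(\eps^{1.01}).
\end{equation}
Take real parts and sum over the steps. By \eqref{boot},
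$$\sum(\sigma_1+\sigma_2)=O(K),\qquad\sum(\sigma_2+\sigma_3)=O(\ell).$$
Hence $k\la\eps^{-1}$, and in particular $k<k_*$. Since $\ell^2/L\to0$, the errors in \eqref{incr} add up to $o(1)$. Also $\Re\zeta'\ge K-o(1)$ and $|\Im\zeta'|\le\Re\zeta'$.

\step{Step 3: The pegs hold the ring in place.}
For $|z|=O(\ell)$,
\begin{equation}\label{flat}
|z-z_0|-r_2=\Im\big((z-z_2)\ov e\big)+O(\ell^2/L).
\end{equation}
Write $\operatorname{sl}(w)=\Im w/\Re w$. Taking $z=z_1$ and $z=z_3$, and using \eqref{sides}, we get
\begin{equation}\label{slopes}
\operatorname{sl}(\zeta)<\operatorname{sl}(e)<\operatorname{sl}(\zeta').
\end{equation}
Adding a positive multiple of $e$ to $\zeta'$ therefore decreases its slope. By \eqref{incr},
$$\operatorname{sl}(\zeta')\le2D_0/K+o(1)=o(1),$$
so $\Im e\le o(1)$ at every step. The first increment in \eqref{incr} then gives
$$\Im\zeta\ge-2D_0-o(1)\sum(\sigma_1+\sigma_2)-o(1)=-o(K).$$
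Thus the three slopes in \eqref{slopes} are all $o(1)$, and $e=1+o(1)$.

By \eqref{masses}, the last quantity in \eqref{first} equals $m_1^2(|\zeta|^2+O(1))$. Hence $\zeta=K(1+o(1))$. The second quantity shows that $z_1+z_2$ has moved by $o(1)$. So $z_1$ and $z_2$ are within $o(K)$ of their initial positions, and $|z_3|\le2\ell$. This closes \eqref{boot}.

Finally, \eqref{flat} gives $0<L-r_2<r_1-r_2=o(K)$ and, with $z=0$, $|z_0|-r_2=K(1+o(1))$. All the conditions defining $\PP$ are now verified.
\end{proof}

\subsection{Control of the normal directions}
The operator
$$\mathcal C(p)=\J(p')\big(D\Psi(U^\sharp(p))\oplus e^{i\alpha}\big)\J(p)$$
on $\X$ preserves $\Omega$. By \eqref{conj}, Lemma \ref{period} and \eqref{interp}, $\mathcal C=\A+\OO(\delta^{1/2})$.

\begin{lemma}\label{diag}
There are real operators $Y=1+\OO(\delta^{1/2})$ and $\DD=\A+\OO(\delta^{1/2})$, with $\DD$ preserving each of the five blocks, such that
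$$Y(p')^{-1}\mathcal C(p)Y(p)=\DD(p)+\OO(\eps^4).$$
\end{lemma}

\begin{proof}
Suppose the left-hand side is $\DD+B$, where $B=\OO(\eps^a)$ is off-diagonal and $\eps^a\le\delta^{1/2}$. This is true for $Y=1$. Solve $\A Z-Z\A=-B$ by Proposition \ref{split}, and replace $Y$ by $Y(1+Z)$. Since $Z(p')-Z(p)=\OO(\delta\eps^a)$, the left-hand side becomes $\DD+\OO(\delta^{1/2}\eps^a)$. We absorb the diagonal part of the remainder in $\DD$ and iterate.
\end{proof}

For $v\in\E$, define
$$x(p,v)=Y(p)^{-1}\J(p)\big(v-U^\sharp(p),0\big)\in\X .$$

\begin{lemma}\label{modul}
If $\|v-U^\sharp(q)\|\le\eps$, there is a unique $p$ with $|p-q|\le\eps^{1/2}$ and $x(p,v)^c=0$. It depends continuously on $(q,v)$, and
$$\delta|p-q|+|x(p,v)-x(q,v)|\la|x(q,v)^c| .$$
\end{lemma}

\begin{proof}
Use the variable $y=\Xi(q)(p-q)\in\X^c$, and note that $\J(\V y,0)=(0,y)$. On the convex set $|p-q|\le\eps^{1/2}$, the derivative of $x(p,v)$ with respect to $y$ is minus the inclusion $\X^c\to\X$, up to $O^*(\delta^{1/2}+\eps^{1/2}/\delta)$. We conclude by the contraction principle.
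\end{proof}

By Proposition \ref{split} (iii),
$$|x^+|_p^2=\mathbf i\,\Omega\big(Y(p)x^+,\ov{Y(p)x^+}\big)$$
defines a norm on $\X^+$, equal to $(1+o(1))|x^+|$. The next lemma shows that it is almost conserved.

\begin{lemma}\label{onestep}
Let $p\in\PP$, and assume that $x=x(p,v)$ satisfies $x^c=0$ and $|x|\le2\eps^2$. Let $\hat v-\Psi(v)$ be negligible. Let $\hat p$ be given by Lemma \ref{modul} applied to $(p',\hat v)$, and put $\hat x=x(\hat p,\hat v)$. Then $|\hat p-p'|\le\eps^3$ and
$$|\hat x^+|_{\hat p}\le|x^+|_p+O^*(\eps^4),\qquad|\hat x^s|\le|x^s|+O^*(\eps^4),\qquad|\hat x^u-\A x^u|\le L^{-4}\eps^2 .$$
\end{lemma}

\begin{proof}
By \eqref{invar} and Lemma \ref{period},
$$\hat v-U^\sharp(p')=D\Psi(U^\sharp(p))\big(v-U^\sharp(p)\big)+O^*(\eps^4).$$
By Lemma \ref{diag}, this reads $x(p',\hat v)=\DD(p)x+O^*(\eps^4)$. Since $(\DD x)^c=0$, Lemma \ref{modul} gives $|\hat p-p'|\le\eps^3$ and $\hat x=\DD(p)x+O^*(\eps^4)$. The last two estimates follow from Proposition \ref{split} (ii).

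For the first one, we have $Y(p')\DD(p)x^+=\mathcal C(p)Y(p)x^++O^*(\eps^4|x^+|)$, and $\mathcal C(p)$ is real and preserves $\Omega$. Hence $|\DD(p)x^+|_{p'}=(1+O^*(\eps^4))|x^+|_p$. Replacing $p'$ by $\hat p$ changes the norm by a factor $1+O^*(\eps^3)$.
\end{proof}

\subsection{Conclusion}
\step{Step 1: A family of initial data.}
For $\xi\in\X^u$ with $|\xi|\le2\eps^2$, let $u$ be the solution with
$$u(0)=u_*+\Pi_{[0,L^3]}\big(U^\sharp(p_{\rm in})+\V(p_{\rm in})\xi\big).$$
By \eqref{masses},
$$\|u(0)-u_*\|_N\le C\big(\sqrt{m_1}K^N+\sqrt{m_0}L^N\big)+O^*(\eps^{0.59})\le CK^{-2}\le K^{-1}.$$
Split $u=u_{\rm lo}+u_{\rm hi}$ as in Lemma \ref{barrier}, and let $v_k=e^{ik\alpha}u_{\rm hi}(k\tau)$. The function $U^\sharp+\V\xi$ is localized, and $u_*$ has rapidly decaying coefficients by Lemma \ref{tail}. Hence, with $I=[K/2,2K]$, the following are negligible:
$$v_0-U^\sharp(p_{\rm in})-\V(p_{\rm in})\xi,\qquad\|u_{\rm lo}(0)-u_*\|_1,\qquad\Pi_{I^+}u(0).$$
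Lemma \ref{modul} gives $p_0\in\PP$ with $|p_0-p_{\rm in}|\le\eps$, such that $x_0=x(p_0,v_0)$ satisfies
\begin{equation}\label{x0}
x_0^c=0,\qquad x_0=\xi+O^*(\delta^{1/2}\eps^2).
\end{equation}

\step{Step 2: Continuation.}
We claim that, as long as $k<k_*$, $|x_l^u|\le\eps^2$ and $p_l$ has not arrived for all $l\le k$, Lemma \ref{onestep} applies to $(p_k,v_k,v_{k+1})$ and defines $(p_{k+1},x_{k+1})$, and that
\begin{equation}\label{gap}
\|\Pi_{I^+}u(t)\|<\eps^{0.55}\qquad\text{for }0\le t\le(k+1)\tau .
\end{equation}
We argue by induction on $k$. Proposition \ref{lever} gives $p_k\in\PP$. Summing the estimates of Lemma \ref{onestep} and using \eqref{x0}, we find
$$|x_k^e|+|x_k^s|\la\delta^{1/2}\eps^2+k_*\eps^4,$$
so that $|x_k|\le2\eps^2$.

Suppose that the bound in \eqref{gap} holds up to a time $t\in[k\tau,(k+1)\tau]$. Since $k_*\tau\le\eps^{-1.01}$, Lemma \ref{barrier} applies on $[0,t]$. Up to a negligible source, $u_{\rm lo}$ solves $i\dot w=\Pi_{[0,K)}\T(w)$, a finite-dimensional system which preserves $M$, $P$ and $\mathcal H$. So $M(u_{\rm lo})-1$ and $F_\mu(u_{\rm lo})$ are negligible, and Lemma \ref{tail} shows that $\Pi_{I^+}u_{\rm lo}$ is negligible. By Lemma \ref{period},
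$$e^{ik\alpha}u_{\rm hi}(t)=\Phi_{t-k\tau}v_k+\text{negligible}=U(p_k,t-k\tau)+O^*(\eps^{0.59}).$$
Since $U$ is localized, we get $\|\Pi_{I^+}u(t)\|\la\eps^{0.59}$. By continuity \eqref{gap} holds, and $v_{k+1}-\Psi(v_k)$ is negligible. This proves the claim. All these objects depend continuously on $\xi$.

\step{Step 3: Choice of $\xi$.}
We show that for some $\xi$ and some $k\le k_*$, the point $p_k$ has arrived while $|x_l^u|\le\eps^2$ for all $l\le k$. Assume the contrary. In the finite-dimensional space $\X^u$, set
$$O_{-1}=\{|\xi|<2\eps^2\},\qquad O_k=\{\xi\in O_{k-1}:|x_k^u|<\eps^2\}.$$
By Step 2, $x_k$ is defined and continuous on $\ov{O_{k-1}}$ for $k\le k_*$. We prove by induction that
$$|x_k^u|>\eps^2\ \text{ on }\partial O_{k-1},\qquad\deg(x_k^u,O_{k-1},0)=\pm1 .$$
For $k=0$ this follows from \eqref{x0}. If it holds for $k$, then $|x_k^u|=\eps^2$ on $\partial O_k$, and $\deg(x_k^u,O_k,0)=\pm1$ by excision. On $\partial O_k$,
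$$|\A x_k^u|\ge(1+L^{-3})\eps^2,\qquad|x_{k+1}^u-\A x_k^u|\le L^{-4}\eps^2 .$$
So $|x_{k+1}^u|>\eps^2$ there, and the linear homotopy from $x_{k+1}^u$ to $\A x_k^u$ does not vanish there. As $\A$ is invertible, the assertion holds for $k+1$.

In particular $O_{k_*-1}$ is not empty. Any of its points gives a sequence $p_0,\dots,p_{k_*}$ which contradicts Proposition \ref{lever}.

\step{Step 4: Growth of the norm.}
Take $\xi$ as in Step 3, let $k$ be the first step of arrival, and put $T=k\tau$. Then $T\le\eps^{-1.01}\le K^C$, and the rescaling of time by $2\pi$ only changes $C$. By Proposition \ref{lever}, $p_k\in\PP$ and $|z_3|\ge\ell$. We have
$$u(T)=u_{\rm lo}(T)+e^{-ik\alpha}U(p_k)+O^*(\eps^{0.59}).$$
On the disc $|z-z_3|\le1$, \eqref{pt1} shows that $u_{\rm lo}$, $U_1$ and $U_2$ are negligible and that $U_0\la\eps^{3/4}$. The mass of $u(T)$ in this disc is therefore at least $cm_3$, and
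$$\|u(T)\|_s^2\ge cm_3\ell^{2s}\ge cK^{-2N-4+2\gamma(s-1)}\ge cK^4\ge K^2 .$$
Theorem \ref{th1} is proved. \qed

\section{Proof of Theorem \ref{th2}}\label{proof2}

The Gaussian $\phi_0$ is a global minimizer for $\mu=1$ \cite{GGT,Sch}. Apply Theorem \ref{th1} to it with $K^3$ in place of $K$, and let $u$ and $T$ be the resulting solution and time. Then $\tilde u(t)=K^{-2}u(K^{-4}t)$ solves \eqref{lll}, and
$$\|\tilde u(0)\|_N\le CK^{-2}\le K^{-1},\qquad\|\tilde u(K^4T)\|_s\ge K .$$
This proves (i). For the lower bound in (ii), apply (i) with $s=N=k$ and $K=t^{1/C}$. The upper bound is \eqref{upper}. \qed

\end{document}
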